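\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\N{\mathbb N}
\def\A{\mathbb A}
\def\PP{\mathbb P}
\def\Qb{\overline{\mathbb Q}}
\def\Ob{\overline{\Omega}}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cF{\mathcal F}
\def\cK{\mathcal K}
\def\cL{\mathcal L}
\def\cO{\mathcal O}
\def\eps{\varepsilon}
\def\Gal{\mathrm{Gal}}

\begin{document}

\title{\bf On Siegel's theorem for finite covers of affine space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, at all points of $\Z^m$ outside a hypersurface, the Galois
group of an extension of $\Q(T_1,\dots,T_m)$ specializes to a subgroup of
index at most $e^{2m}$ times the order of the inertia group at
$(\infty,\dots,\infty)$. This gives the Lang--Vojta conjecture over $\Z$
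for general hypersurfaces of $\A^m\times\PP^1$ of degree greater than
$e^{2m}$ over $\A^m$, in every dimension $m$.
\end{abstract}

\section{Introduction}

Little is known about the location of the exceptions to Hilbert's
irreducibility theorem when there are several parameters. Let
$F(T_1,\dots,T_m,Y)$ be a polynomial with rational coefficients and with
Galois group $G$ over $\Q(T_1,\dots,T_m)$. Cohen \cite{Co} proved that
$F(t,Y)$ has group $G$ for all but $O(B^{m-1/2}\log B)$ points $t\in\Z^m$
of size at most $B$. Castillo and Dietmann \cite{CD} showed that a given
subgroup of index $n$ occurs $O(B^{m-1+1/n+\eps})$ times; see \cite{BPW}
for recent work on such counting problems.

For $m=1$ much more is true. By Siegel's theorem \cite{Si}, a curve with
infinitely many integral points has at most two points at infinity. Thus a
subgroup which occurs for infinitely many integers $t$ has index at most
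twice the order of the inertia group at infinity. Siegel's theorem is the
basis of the finiteness results of M\"uller \cite{Mu}, among others.

For $m\ge2$, the Lang--Vojta conjecture (see \cite{Vo1}) predicts that the
integral points on a variety of log general type are not Zariski dense. It
is known for subvarieties of semiabelian varieties, by work of Faltings
\cite{Fa} and Vojta \cite{Vo2}. It is also known when the divisor at infinity has
enough components with suitable positivity, by the method of Corvaja and
Zannier \cite{CZ} and its developments \cite{Au,HL,Le2,RV}, and for some
specially constructed irreducible divisors (see \cite{CGMP}). Over $\Z$
one also has the extensions of Runge's method due to Levin \cite{Le1} and
Le Fourn \cite{LF}, which need the points to keep away from the common
intersection of the components at infinity. A general cover of $\A^m$,
compactified over $(\PP^1)^m$, escapes all these results. It has no non
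constant map to a semiabelian variety, it has only $m$ components at
infinity, none of which is big, and its integral points accumulate
precisely where these components meet.

In this paper, we extend the above consequence of Siegel's theorem to any
number of parameters. Let $E$ be a finite Galois extension of
$\Q(T_1,\dots,T_m)$ with group $G$. Let $Z$ be the spectrum of the integral
closure of $\Q[1/T_1,\dots,1/T_m]$ in $E$. The group $G$ acts transitively
on each geometric fibre of $Z\to\A^m$. We write
$$
\iota=\iota(E)
$$
for the order of the stabilizer of a geometric point above the origin, that
is, above $T=(\infty,\dots,\infty)$. For $t\in\Q^m$ outside a hypersurface,
the fibre above $T=t$ has $|G|$ points. They all generate the same Galois
number field $E_t$, whose group is a subgroup $G_t$ of $G$, defined up to
conjugation. If $E$ is the splitting field of $F$, then $E_t$ is the
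splitting field of $F(t,Y)$, again for $t$ outside a hypersurface.

\section{Results}

Our main result needs no assumption on $E$.

\begin{thm}
\label{thm:Main}
There is a non zero polynomial $P\in\Z[T_1,\dots,T_m]$ such that
$$
[G:G_t]\le e^{2m}\iota
$$
holds for all $t\in\Z^m$ with $P(t)\ne0$.
\end{thm}

Both the linear dependence on $\iota$ and the exponential dependence on $m$
are necessary. Let $a\ge1$, let $K$ be generated by $\sqrt2$ and the $a$th
roots of unity, and let $E=K(U_1,\dots,U_m)$, where
$$
T_1=U_1^a+U_1^{-a},\qquad T_i=U_i+U_i^{-1}\quad(2\le i\le m).
$$
Then $\iota=a$. Taking for the $U_i$ units of norm $1$ in $\Z[\sqrt2]$, we
get a Zariski dense set of points $t\in\Z^m$ with $E_t=K$, that is, with
$[G:G_t]=2^m\iota$.

For the applications, let $F\in\Q[T_1,\dots,T_m,Y]$ have degree $d_i$ in
$T_i$ and degree $n$ in $Y$. The following condition holds on a dense open
subset of the space of all such polynomials.

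\medskip

{\bf Hypothesis (C).} {\it The coefficient of $T_1^{d_1}\cdots T_m^{d_m}$
in $F$ is a polynomial in $Y$ with $n$ distinct roots.}

\begin{cor}
\label{cor:1}
Assume that $F$ is irreducible over $\Q(T_1,\dots,T_m)$ and satisfies
Hypothesis (C). Then, for all $t\in\Z^m$ outside a hypersurface, every
irreducible factor of $F(t,Y)$ has degree at least $e^{-2m}n$. In
particular, if $n>e^{2m}$, then $F(t,Y)$ has no rational root. If moreover
$G=S_n$, then $G_t$ contains $A_n$, and $F(t,Y)$ is irreducible.
\end{cor}

For general $F$, the equation $F=0$ defines a smooth hypersurface $X$ of
$(\PP^1)^{m+1}$, and the divisors $T_i=\infty$ cut out a divisor $D$ with
normal crossings on it. The class $K_X+D$ has multidegree
$(d_1-1,\dots,d_m-1,n-2)$, so $X\setminus D$ is of log general type if
$n\ge3$ and all $d_i\ge2$. Corollary \ref{cor:1} proves the Lang--Vojta
conjecture over $\Z$ for $X\setminus D$ when $n>e^{2m}$. (Points with
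bounded denominators are handled by rescaling the $T_i$.)

Here are two special cases of a more classical kind.

\begin{cor}
\label{cor:2}
Let $n>e^{2m}$.
\begin{itemize}
\item[(i)] Let $f\in\Z[T_1,\dots,T_m]$ have partial degrees $d_1,\dots,d_m$
divisible by $n$. Assume that $T_1^{d_1}\cdots T_m^{d_m}$ occurs in $f$ and
that $Y^n-f$ is irreducible. Then the points $t\in\Z^m$ for which $f(t)$ is
an $n$th power lie on a hypersurface.
\item[(ii)] Let $\Phi(T;X,Y)$ be a binary form of degree $n$ over
$\Z[T_1,\dots,T_{m-1}]$, such that $\Phi(T;Y,1)$ has degree $n$ in $Y$ and
satisfies Hypothesis (C). Let $c$ be a non zero integer. Then, as $(t,x,y)$
runs through the integer solutions of the Thue equation $\Phi(t;x,y)=c$,
the points $(t,y)$ lie on a hypersurface of $\A^m$.
\end{itemize}
\end{cor}

When the numbers $\log|t_i|$ are all comparable, statements of this kind are
accessible through the Subspace Theorem, by the methods of \cite{CZ} and
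\cite{MR}. The difficulty comes from points whose coordinates have very
different sizes. The algebraic numbers being approximated then lie in
number fields which vary with the point. Our proof sends the coordinates to
infinity one size at a time, which gives a chain of number fields, and shows
that the degree of each step of the chain is compensated by the degree of a
cover. Runge's method \cite{Ru} shows that there is a surplus when $G_t$ is
small. An argument of Thue--Siegel--Roth type on the product of all these
covers then bounds the surplus.

In this last argument we impose conditions at one branch for each
embedding of a number field, in the spirit of Bombieri \cite{Bo}. We count
them by means of filtrations and the law of large numbers, as Faltings and
W\"ustholz \cite{FW} do, and we get non vanishing from Faltings's Product
Theorem. The use of nonstandard fields in this subject goes back to
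Robinson and Roquette \cite{RR}, and the treatment of numbers of small
height as constants is familiar from Vojta's moving targets \cite{Vo3}.

\section{Preparations}

In this section, we recall two tools from Diophantine approximation and set
up a language for sequences of algebraic numbers.

We regard $\Qb$ as a subfield of $\C$. For a place $w$ of a number field
$K$, let $|\cdot|_w$ extend the usual real or $p$-adic absolute value, and
put $n_w=[K_w:\Q_w]/[K:\Q]$. Then $\sum_wn_w\log|\xi|_w=0$ for $\xi\in K^*$,
and the $n_w$ of the infinite places add up to $1$. For a finite tuple
${\bf c}$ we put $|{\bf c}|_w=\max_i|c_i|_w$ and
$$
h({\bf c})=\sum_wn_w\log\max(1,|{\bf c}|_w).
$$
The height of a polynomial or of a matrix is that of the tuple of its
coefficients. For a multi-index $a$, we write $|a|$ for the sum of its
entries.

We use Siegel's lemma in the following form (see \cite{BV}, or
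\cite[Section 2.9]{BG}).

\begin{lem}
\label{lem:Siegel}
Let $\Lambda$ be a matrix over a number field $K$, with $q$ columns and rank
at most $q/2$. Its kernel contains a non zero vector of $K^q$ of height at
most $h(\Lambda)+\log q+C(K)$, where $C(K)$ depends only on $K$.
\end{lem}

The next statement is a weak form of Faltings's Product Theorem \cite{Fa};
see Evertse \cite{Ev} and R\'emond \cite{Re} for explicit versions.

\begin{lem}
\label{lem:Product}
Let $q\ge2$ and $k_1,\dots,k_q$ be positive integers, and let $\eta>0$.
There is a constant $C$ with the following property. Let $D_1,\dots,D_q$ be
positive integers with $D_i\ge CD_{i+1}$. Let $P\in\Q[Y_1,\dots,Y_q]$ be non
zero and of degree at most $D_i$ in the block $Y_i$ of $k_i$ variables. Let
$y_i\in\Q^{k_i}$. Assume that all derivatives of $P$ of order
$(a_1,\dots,a_q)$ with $\sum|a_i|/D_i\le\eta$ vanish at $(y_1,\dots,y_q)$.
Then some $y_i$ is a zero of a non zero polynomial in $\Z[Y_i]$ of degree at
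most $C$ and height at most $C(D_1+h(P))/D_i$.
\end{lem}

The usual conclusion is that the point lies on a proper product subvariety,
defined over a field of bounded degree, whose factors satisfy such bounds
for their degrees and heights. One gets our polynomial by specializing the
Chow form of a proper factor and taking the norm to $\Q$.

\medskip

Fix a non principal ultrafilter on the positive integers. We say that a
property holds for {\it almost all} $\nu$ if it holds on a member of the
ultrafilter. Limits of sequences, and the symbols $O$ and $o$ applied to
them, refer to the ultrafilter. Let $\Omega$ be the field of sequences
$(\xi_\nu)$ of rational numbers, two sequences being identified when they
agree for almost all $\nu$. The sequences of algebraic numbers of bounded
degree form an algebraic closure $\Ob$ of $\Omega$. We put
$\Gamma=\Gal(\Ob/\Omega)$. A finite Galois extension $\cL=\Omega(\xi)$
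consists of the sequences with terms in the fields $\cL_\nu=\Q(\xi_\nu)$.
For almost all $\nu$ these fields are Galois over $\Q$, with the same group
as $\cL/\Omega$, and this group acts term by term. The constant sequences
form a copy of $\Qb$, and $\Qb\cap\Omega=\Q$.

Let $\lambda=(\lambda_\nu)$ be a real sequence tending to infinity, and put
$$
\cK=\{\xi\in\Ob: h(\xi)=o(\lambda)\},\qquad
\cF=\{\xi\in\Ob: h(\xi)=O(\lambda)\}.
$$
By the standard height inequalities, these are algebraically closed fields,
stable under $\Gamma$. By Liouville's inequality,
$$
v(\xi)=-\lim\frac{\log|\xi_\nu|}{\lambda_\nu}
$$
is a real valuation on $\cF$, trivial on $\cK$. Let $\sigma\in\Gamma$. A
tuple $b$ over $\cK$ is the {\it $\sigma$-limit} of a tuple $\zeta$ over
$\cF$ if $v(\sigma(\zeta_i-b_i))>0$ for all $i$. There is at most one such
$b$, and taking $\sigma$-limits commutes with polynomial maps over $\cK$.

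\begin{lem}
\label{lem:local}
Let $\cA\subset\cK$ be an algebraically closed field stable under $\Gamma$.
Let $y$ be a tuple over $\Omega\cap\cF$, algebraically independent over
$\cA$, with all $v(y_i)>0$. Let $\zeta$ be a tuple which is integral over
$\cA[y]$.
\begin{itemize}
\item[(i)] Every conjugate of $\zeta$ over $\cA(y)$ has a $\sigma$-limit,
with coordinates in $\cA$. The number $\rho(\zeta,b)$ of conjugates with
$\sigma$-limit $b$ does not depend on $\sigma$. Moreover,
$\rho(\tau\zeta,\tau b)=\rho(\zeta,b)$ for $\tau\in\Gamma$.
\item[(ii)] There is a linear form $\ell$ over $\Z$, taking distinct values
at these limits, such that $\theta=\ell(\zeta)$ generates $\cA(y,\zeta)$
over $\cA(y)$. Its minimal polynomial $F(y,U)$ satisfies
$F(0,U)=\prod_b(U-\ell(b))^{\rho(\zeta,b)}$.
\end{itemize}
\end{lem}

\begin{proof}
A coordinate $\xi$ of a conjugate satisfies a monic equation $f(y,\xi)=0$
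over $\cA[y]$. Hence $v(\sigma\xi)\ge0$ and $v(\sigma(f(0,\xi)))>0$, so that
$\xi$ has a root of $f(0,U)$ as its $\sigma$-limit. The limits therefore lie
in a finite set independent of $\sigma$. Choose $\ell$ injective on this set
and on the set of conjugates $\zeta'$ of $\zeta$. Taking $\sigma$-limits in
$F(y,U)=\prod(U-\ell(\zeta'))$, we get (ii), and also the independence of
$\sigma$. The last claim of (i) follows on applying $\tau$ to $F$.
\end{proof}

We call $\rho(\zeta,b)$ the {\it local degree} at $b$ of $\zeta$ over
$\cA(y)$.

Finally, we need Eisenstein's theorem in a uniform version. Let $\cA$ be a
subfield of $\Ob$. A sequence of power series in $Y=(Y_1,\dots,Y_k)$ is
{\it bounded over $\cA$} if there is a finite tuple ${\bf c}$ over $\cA$
such that, for almost all $\nu$ and for all $a$, the coefficient of $Y^a$ in
the $\nu$th series lies in $\Q({\bf c}_\nu)$ and has absolute value at most
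$\max(1,|{\bf c}_\nu|_w)^{|a|+1}$ at every place $w$. We may always enlarge
${\bf c}$ by integer multiples of products of its entries, so these sequences
form a ring containing $\cA[Y]$.

\begin{lem}
\label{lem:Eis}
Consider $q$ polynomial equations over $\cA$ in $Y$ and $X_1,\dots,X_q$,
which have at $Y=0$ a solution in $\cA^q$ with non zero Jacobian. Then the
power series $X_i(Y)$ extending this solution are bounded over $\cA$.
\end{lem}

\begin{proof}
After a translation and a linear transformation, the system reads
$X=\Psi(Y,X)$, where the monomials $1,X_1,\dots,X_q$ do not occur in $\Psi$.
By induction, the coefficient of $Y^a$ in $X_i$ is a polynomial of degree at
most $2|a|-1$ in the coefficients of $\Psi$, with non negative integer
coefficients. The sum of these integers is obtained by replacing all the
coefficients of $\Psi$ by $1$. It grows at most geometrically with $|a|$, by
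the analytic implicit function theorem.
\end{proof}

\section{Proofs}

Throughout this section, $t=(t_1,\dots,t_m)\in\Omega^m$ is a sequence of
points of $\Z^m$ such that $t_1,\dots,t_m$ are algebraically independent over
$\Q$. In particular, each $|t_i|$ tends to infinity. We put $x_i=1/t_i$.

We split $\{1,\dots,m\}$ into blocks $J_1,\dots,J_r$, of sizes
$m_1,\dots,m_r$, such that $\log|t_i|/\log|t_j|$ has a finite positive limit
if $i$ and $j$ lie in the same block, and tends to $0$ if $i$ lies in an
earlier block than $j$. We write $x_{\le s}$ for the tuple of the $x_i$ with
$i\in J_1\cup\dots\cup J_s$. For each $s$, we can choose powers $u_i$ of the
$x_i$, $i\in J_s$, with fixed positive integer exponents, and a sequence
$\lambda_s$, such that for almost all $\nu$
\begin{equation}
\label{eq:u}
\lambda_s\le-\log|u_i|=h(u_i)\le(1+1/m)\lambda_s\qquad(i\in J_s).
\end{equation}
Then $\lambda_s=o(\lambda_{s+1})$. Let $\cK_s$, $\cF_s$ and $v_s$ be attached
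to $\lambda_s$ as in Section 3. The algebraic closure $\cA_s$ of
$\Q(x_{\le s-1})$ is contained in $\cK_s$ and is stable under $\Gamma$.

We now define finite Galois extensions $E_s\subset\Ob$ of $\Q(x_{\le s})$,
with groups $G_s$, by descending induction. Let $E_r$ be the image of $E$
under an embedding with $T_i\mapsto t_i$. Given $E_s$, let $\cO_s$ be the
integral closure of $\Q[x_{\le s}]$ in $E_s$, and let $Z_s$ be its spectrum.
The inclusion $\cO_s\subset\Ob$ is a point $z_s$ of $Z_s$. We give coordinates
to points by choosing generators of $\cO_s$ which include $x_{\le s}$. For
$s\ge1$, let $\cB_s$ be the set of points of $Z_s(\Ob)$ above
$(x_{\le s-1},0)$. It is a $G_s$-orbit, and we let $\iota_s$ be the order of
the stabilizer of any of its points. All the points of $\cB_s$ generate the
same Galois extension of $\Q(x_{\le s-1})$, which we take as $E_{s-1}$. Thus
$E_0$ is a number field. We put
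$$
n_s=[E_s\cap\Omega:\Q(x_{\le s})],\qquad L_s=\Omega E_0E_1\cdots E_s.
$$
Then $n_0=1$, and our aim is to bound $n_r$.

Let $H_s=\Gal(E_s/E_s\cap\Omega)$. We use a bar to denote the image of a point
in $Z_s/H_s$. So $\Q(\bar z_s)=E_s\cap\Omega$, and $\bar z_s$ is fixed by
$\Gamma$. Put
$$
n_s'=[\cA_s(\bar z_s):\cA_s(x_{\le s})].
$$

\begin{lem}
\label{lem:chain}
We have $n_r\le n_1'\cdots n_r'$ and $\iota_1\cdots\iota_r\le\iota$.
\end{lem}

\begin{proof}
Take $b\in\cB_s$, and view it as a homomorphism $\cO_s\to\cO_{s-1}$. The
field $E_s\cap\cA_s$ lies in the localization of $\cO_s$ at the non zero
elements of $\Q[x_{\le s-1}]$. Hence $b$ embeds it in $E_{s-1}$ over
$\Q(x_{\le s-1})$. Since it is normal over $\Q(x_{\le s-1})$, it is contained
in $E_{s-1}$. Therefore $E'=\Q(\bar z_s)\cap\cA_s$ lies in
$E_{s-1}\cap\Omega$. As $\Q(\bar z_s)$ is a regular extension of $E'$, we get
$$
n_s=n_s'\,[E':\Q(x_{\le s-1})]\le n_s'n_{s-1},
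$$
which gives the first inequality.

Let $G^*\subset G_s$ be the decomposition group of the kernel of $b$. It maps
onto $G_{s-1}$ with kernel of order $\iota_s$. The morphism $Z_{s-1}\to Z_s$
defined by $b$ commutes with $G^*$, and it sends points above the origin to
points above the origin. Comparing stabilizers, we get
$\iota_s\,\iota(E_{s-1})\le\iota(E_s)$. The second inequality follows.
\end{proof}

The $x_i$ with $i\in J_s$ are algebraically independent over $\cA_s$, but they
may well be dependent over $\cK_s$. Let $k_s$ be their transcendence degree
over $\cK_s$, so that $1\le k_s\le m_s$. By Noether normalization, there is a
tuple $y_s$ of $k_s$ linear forms in the $u_i$, $i\in J_s$, with coefficients
in $\Z$, which is algebraically independent over $\cK_s$ and such that these
$u_i$ are integral over $\cK_s[y_s]$. Then $z_s$ is integral over $\cK_s[y_s]$
too. We put
$$
N_s=[\cK_s(z_s):\cK_s(y_s)].
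$$
For $\sigma\in\Gamma$, let $b_s(\sigma)$ be the $\sigma$-limit of $z_s$ with
respect to $v_s$. It belongs to $\cB_s$, so it depends only on the restriction
of $\sigma$ to $L_r$. Let $\rho_s$ be the largest of the local degrees of $z_s$
over $\cK_s(y_s)$ at the points $b_s(\sigma)$. We shall estimate the number
\begin{equation}
\label{eq:gamma}
\gamma=[L_r:L_0]\prod_{s=1}^r\frac{\rho_s}{N_s}
\end{equation}
from above and from below.

The first step is a form of Runge's argument.

\begin{lem}
\label{lem:Runge}
Let $b=b_s(\sigma)$. Let $\iota'$ be the order of its stabilizer in $H_s$, and
let $\beta$ be the number of conjugates of $\bar b$ under $\Gamma$. Then
$$
\frac{\iota'}{\beta}\le\frac{m_s^{m_s}}{m_s!}\cdot\frac{\iota_s}{n_s'}.
$$
\end{lem}

\begin{proof}
We write $l=m_s$, $v=v_s$, $\cA=\cA_s$ and $x=(x_i)_{i\in J_s}$. Taking
$\sigma$-limits gives an equivariant map from the free orbit $G_sz_s$ to
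$\cB_s$, whose fibres have $\iota_s$ elements. Hence $|H_s|\iota_s/\iota'$
points have their limit in $H_sb$, and they form $\iota_s/\iota'$ orbits under
$H_s$. So the local degree of $\bar z_s$ over $\cA(x)$ at $\bar b$ is at most
$\iota_s/\iota'$. By Lemma \ref{lem:local}, the same holds at the conjugates of
$\bar b$.

Let $\theta=\ell(\bar z_s)\in\Omega$ be given by Lemma \ref{lem:local} over
$\cA(x)$. For each of the $\beta$ conjugates $\alpha$ of $\ell(\bar b)$, let
$R_\alpha$ be the localization of $\cA[x,\theta]$ at the ideal
$(x,\theta-\alpha)$. The dimension of $R_\alpha/(x)$ over $\cA$ is the local
degree considered above.

Let $\eps>0$ and let $D$ be a large real number. Let $I\subset\cA[x]$ be
generated by the monomials $x^a$ with $v(x^a)\ge(l+\eps)D$, and put
$\Pi=\prod_{i\in J_s}v(x_i)$. As $D$ tends to infinity, we have
$$
\sum_\alpha\dim R_\alpha/IR_\alpha\le\frac{\beta\iota_s}{\iota'}\dim\cA[x]/I
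\sim\frac{\beta\iota_s}{\iota'}\cdot\frac{(l+\eps)^lD^l}{l!\,\Pi}.
$$
On the other hand, the elements $x^a\theta^j$ with $0\le a_i\le D/v(x_i)$ and
$0\le j<n_s'$ are linearly independent over $\cA$, and their number is
asymptotic to $n_s'D^l/\Pi$.

Assume that the lemma is false. Then, for some $\eps>0$ and all large $D$, a non
trivial linear combination $\phi$ of these elements lies in every $IR_\alpha$.
The space of such combinations is stable under $\Gamma$, so its reduced echelon
basis is fixed by $\Gamma$. We may thus take the coefficients of $\phi$ in
$\cA\cap\Omega$, and then $\phi$ is a non zero element of $\Omega$. The
valuation $v\circ\sigma$ is non negative on $R_{\ell(\bar b)}$, whence
$v(\phi)\ge(l+\eps)D$. However, the logarithm of the denominator of $\phi$ is at
most
$$
\sum_{i\in J_s}\frac{D}{v(x_i)}\log|t_i|+n_s'h(\theta)+o(\lambda_s).
$$
This shows that $v(\phi)-lD$ is bounded above independently of $D$, which is a
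contradiction.
\end{proof}

\begin{lem}
\label{lem:upper}
We have $\gamma\le e^{m-1}\iota/n_r$.
\end{lem}

\begin{proof}
Fix $s$, and choose $b=b_s(\sigma)$ at which the local degree is $\rho_s$. We
keep the notation $\iota'$ and $\beta$, and we write $\cK$, $y$, $z$ for
$\cK_s$, $y_s$, $z_s$. Put
$$
d=[\cK(z):\cK(\bar z)],\qquad \bar N=[\cK(\bar z):\cK(y)]=N_s/d.
$$
Let $\bar\rho$ be the local degree of $\bar z$ over $\cK(y)$ at $\bar b$. Since
$\Gamma$ fixes $\bar z$, the local degree is the same at all the conjugates of
$\bar b$. Hence $\beta\bar\rho\le\bar N$.

The orbit of $z$ under $\Gal(\Ob/L_{s-1})$ consists of $[L_s:L_{s-1}]$ points
above $\bar z$, each of degree $d$ over $\cK(\bar z)$. We can therefore select
$c\ge[L_s:L_{s-1}]/d$ of them which are pairwise non conjugate over
$\cK(\bar z)$. They are also pairwise non conjugate over $\cK(y)$, since an
isomorphism sending one of them to another fixes $\bar z$. The point $b$ is
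defined over $L_{s-1}$. So, by Lemma \ref{lem:local}, each selected point has
$\rho_s$ conjugates over $\cK(y)$ with $\sigma$-limit $b$.

We obtain $c\rho_s$ distinct points of $Z_s$ with $\sigma$-limit $b$. Their
images in $Z_s/H_s$ are among the $\bar\rho$ conjugates of $\bar z$ with
$\sigma$-limit $\bar b$. An $H_s$-orbit contains at most $\iota'$ points with
$\sigma$-limit $b$. Thus $c\rho_s\le\iota'\bar\rho$, and
$$
[L_s:L_{s-1}]\,\frac{\rho_s}{N_s}\le\frac{c\rho_s}{\bar N}
\le\frac{\iota'}{\beta}\le e^{m_s-1}\frac{\iota_s}{n_s'},
$$
by Lemma \ref{lem:Runge} and the inequality $l^l/l!\le e^{l-1}$. It remains to
multiply over $s$ and to use Lemma \ref{lem:chain}.
\end{proof}

The next lemma contains the approximation argument. The point is that its bound
does not depend on the degrees of the varying fields.

\begin{lem}
\label{lem:lower}
We have $\gamma\ge e^{-m-1}$.
\end{lem}

\begin{proof}
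Put $k=k_1+\dots+k_r$ and $\mu_s=(1+1/m)m_s$, and define $\tau_0>0$ by
\begin{equation}
\label{eq:tau}
\tau_0^k=\frac{k!}{\gamma}\prod_{s=1}^r\left(\frac{k_s}{\mu_s}\right)^{k_s}.
\end{equation}
It suffices to prove that $\tau_0\le k+1$. Indeed, we have
$(k+1)^k/k!\le e^k$, $(m_s/k_s)^{k_s}\le e^{m_s-k_s}$ and $(1+1/m)^k\le e$. We
therefore assume that
$$
\frac{k\tau_0}{k+1}=k+4\delta\qquad\text{with }\delta>0.
$$

\medskip
\noindent{\it Step 1. The functions attached to one block.}
In this step we fix $s$, and we omit it from all symbols except $k_s$. Let
$\theta=\ell(z)$ and $F(Y,U)$ be given by Lemma \ref{lem:local} over $\cK(y)$.
Then $\alpha(\sigma)=\ell(b(\sigma))$ is a root of $F(0,U)$ of multiplicity at
most $\rho$.

The ring $\cK[u,\theta]$ is a finite $\cK[y]$-module contained in
$\cK(y,\theta)$. So there is a non zero $\Delta\in\cK[Y]$ with
$\Delta(y)\cK[u,\theta]\subset\cK[y,\theta]$. In particular,
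$u_i={\bf u}_i(y,\theta)$, where ${\bf u}_i\in\Delta^{-1}\cK[Y,U]$. We choose
generators $g_1=1,g_2,\dots$ of this module, matrices over $\cK[y]$ expressing
multiplication by $\theta$ and by the $u_i$ on them, and expressions for the
$\Delta(y)g_i$ as polynomials in $y$ and $\theta$ of degree less than $N$ in
$\theta$.

Since $\cK$ is algebraically closed, $F$ is absolutely irreducible, and so is
$F_\nu$ for almost all $\nu$. The finitely many identities just chosen, and
those expressing $y$ linearly in $u$, then hold for almost all $\nu$ in the
function field $\Qb(Y)[U]/(F_\nu)$. We work at such an index, and we omit it from
the notation. For $d\ge1$, the {\it monomials of size $d$} are the elements
$$
\Delta\,{\bf u}^aU^j\qquad(0\le a_i\le d,\quad 0\le j<N)
$$
of this function field.

For a root $\alpha$ of $F(0,U)$, Hensel's lemma gives a factorization
$F=F_\alpha F_\alpha^*$ into monic polynomials in $U$ over $\Qb[[Y]]$, where
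$F_\alpha(0,U)$ is a power of $U-\alpha$ and $F_\alpha^*(0,\alpha)\ne0$. Also,
let $\Theta(Y)$ be the root of $F$ which is a power series in $Y-y$ with constant
term $\theta$.

We claim that there are finite tuples ${\bf c}$ over $\cK$ and ${\bf c}'$ over
$\cF$, and a constant $C_1\ge1$ with $h({\bf c}')\le C_1\lambda$, such that the
following hold for almost all $\nu$. Here $A_w=\max(1,|{\bf c}|_w)$ and
$B_w=\max(1,|{\bf c}'|_w)$.
\begin{itemize}
\item[(a)] As $d$ tends to infinity, at least $(N+o(1))d^{k_s}$ monomials of size
$d$ are linearly independent over $\Qb$.
\item[(b)] A monomial of size $d$ is represented by a polynomial of degree less
than $N$ in $U$ and at most $C_1d$ in $Y$, whose coefficients are at most $A_w^d$
at every place $w$.
\item[(c)] In the remainder of this polynomial modulo $F_\alpha$, the coefficient
of $Y^aU^j$ is at most $A_w^{d+|a|}$ at every place $w$.
\item[(d)] After the substitution $U=\Theta(Y)$, the coefficient of $(Y-y)^a$ in a
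monomial of size $d$ is at most $B_w^{|a|+1}\prod_i\max(1,|u_i|_w)^d$ at every
finite place $w$.
\item[(e)] For $\sigma\in\Gamma$, the series $\sigma\Theta$ converges on the closed
polydisc of radius $e^{-C_1\lambda}$ around $y$, and its values there are roots of
$\sigma F_{\alpha(\sigma)}$.
\end{itemize}

For (a), put $N'=[\Qb({\bf u}):\Qb(Y)]$. Since $Y$ is linear in ${\bf u}$, the
polynomials of total degree at most $d$ in ${\bf u}$ span a space of dimension at
least $(N'+o(1))d^{k_s}/k_s!$. A basis of this space is given by the standard
monomials ${\bf u}^a$ with $|a|\le d$, for a graded monomial order. The exponents
of all the standard monomials form a finite disjoint union of translates of
coordinate orthants $\N^I$ with $|I|\le k_s$. At least $N'$ of these must have
$|I|=k_s$. So at least $(N'+o(1))d^{k_s}$ standard monomials have all $a_i\le d$.
Multiplying them by $\Delta U^j$ for $j<N/N'$, we get (a).

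Property (b) follows by multiplying $O(d)$ of the matrices chosen above. The
Jacobian of the equations $F=F_\alpha F_\alpha^*$ at $Y=0$ is, up to sign, the
resultant of the two factors. Hence their coefficients are bounded over $\cK$ by
Lemma \ref{lem:Eis}, and (c) follows from (b). Since
$\Delta(y)\,\partial_UF(y,\theta)\ne0$, the same lemma shows that $\Theta$ and the
${\bf u}_i(Y,\Theta)$, as series in $Y-y$, are bounded over $\cF$. Their constant
terms are $\theta$ and the $u_i$. This gives (d) and the convergence in (e).

Finally, let $\alpha=\alpha(\sigma)$. We have $|y|=O(e^{-\lambda})$, while $A_w$ at
the infinite places and $|\sigma\theta|$ are at most $e^{o(\lambda)}$. So the
coefficients of $\sigma F_\alpha$ and $\sigma F_\alpha^*$ converge on our polydisc,
and $(\sigma F_\alpha^*)(y,\sigma\theta)$ differs from $\sigma(F_\alpha^*(0,\theta))$
by at most $e^{-\lambda+o(\lambda)}$. The latter number has valuation $0$, because
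$\alpha$ is the $\sigma$-limit of $\theta$. Hence $\sigma F_\alpha^*$ does not vanish
at $(y,\sigma\theta)$, and (e) follows by analytic continuation.

We take the same $C_1$ for all $s$. We also fix a finite Galois extension $\cL$ of
$\Omega$ containing $L_r$ and all the above data, for all $s$. Only the restriction
of $\sigma$ to $\cL$ matters, so (e) involves finitely many conditions.

\medskip
\noindent{\it Step 2. Choice of the parameters.}
We fix an integer $M\ge2$ with $M\ge2[E_0:\Q]\tau_0^2/\delta^2$, and we put
$$
\omega=M(k+2\delta),\qquad\eta=\frac{\delta}{2C_1},\qquad
C_2=2C_1\bigl([\cL:\Omega]N_1\cdots N_r\bigr)^M.
$$
Let $C_3$ be the constant of Lemma \ref{lem:Product} for the list $k_1,\dots,k_r$
repeated $M$ times, and with $\eta/(2C_2)$ in place of $\eta$. There is an $\eps_0>0$
such that, for all $s$ and almost all $\nu$,
\begin{itemize}
\item[(f)] $y_s$ is not a zero of a non zero polynomial over $\Z$ of degree at most
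$C_3$ and height at most $\eps_0\lambda_s$.
\end{itemize}
Otherwise, such polynomials of least height would give an algebraic relation for $y_s$
over $\cK_s$.

Let $\eps>0$ be small. From now on, constants implied by $O$ may depend on everything
fixed so far, but not on $\eps$ or on the choices which follow. We choose indices
$\nu_1,\dots,\nu_M$, one after the other, at which (a)--(f) hold. A subscript $js$
refers to the block $s$ at the index $\nu_j$. We can arrange that
$\lambda_{11}\ge1/\eps$, and that each term of the list
$$
\lambda_{11},\dots,\lambda_{1r},\lambda_{21},\dots,\lambda_{Mr}
$$
is at least $2C_3$ times the preceding one. We can also arrange that
$h({\bf c}_{js})\le\eps\lambda_{js}$, that $A_{js,w}\le e^{\eps\lambda_{js}}$ at the
infinite places, and that $|Y_{js}|\le e^{-(1-\eps)\lambda_{js}}$ on the polydisc of (e).

Let $K$ be the compositum of the number fields $\cL_{\nu_j}$. Its degree is at most
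$[\cL:\Omega]^M$. Finally, let $Q$ be a parameter which tends to infinity with all the
above fixed. The symbol $o$ now refers to $Q$. We put
$$
d_{js}=\left\lfloor\frac{k_sQ}{\mu_s\lambda_{js}}\right\rfloor\le\frac{Q}{\lambda_{js}}.
$$
We use separate variables $(Y_{js},U_{js})$ for each pair $(j,s)$. The {\it weight} of a
multi-index $a=(a_{js})$ for the variables $Y$ is $\sum|a_{js}|\lambda_{js}/Q$.

\medskip
\noindent{\it Step 3. The auxiliary function.}
Let $W_{js}$ be the $K$-span of the monomials of size $d_{js}$, with a basis chosen among
them. Put $W_j=\bigotimes_sW_{js}$ and $W=\bigotimes_jW_j$. For
$\sigma_0\in\Gal(E_0/\Q)$, let $S(\sigma_0)$ be the set of tuples
$(\alpha_1(\sigma),\dots,\alpha_r(\sigma))$, where $\sigma\in\Gamma$ extends $\sigma_0$.
It has at most $[L_r:L_0]$ elements. We look for a non zero $R\in W$ with the following
property.
\begin{itemize}
\item[$(*)$] For each $\sigma_0$ and each choice of $M$ tuples
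$(\alpha_{j1},\dots,\alpha_{jr})\in S(\sigma_0)$, the remainder of $R$ modulo all the
polynomials $F_{js,\alpha_{js}}$ has no term of weight less than $\omega$.
\end{itemize}
This is a finite system of linear equations in the coordinates of $R$. By (c), its
matrix has height $O(\eps Q)$. We now bound its rank.

Fix $\sigma_0$. For $0\le\tau\le\tau_0$, let $W_j(\tau)$ consist of the elements of $W_j$
whose remainders, for all the tuples in $S(\sigma_0)$, have no term of weight less than
$\tau$. Its codimension is at most
$$
[L_r:L_0]\,\rho_1\cdots\rho_r\,\frac{(\tau^k+o(1))Q^k}{k!\prod_s\lambda_{js}^{k_s}}
\le\left(\frac{\tau^k}{\tau_0^k}+o(1)\right)\dim W_j,
$$
by (a), \eqref{eq:gamma} and \eqref{eq:tau}. Choose a basis of $W_j$ adapted to this
filtration. The {\it order} of a basis element is the largest $\tau\le\tau_0$ for which it
lies in $W_j(\tau)$. For large $Q$, the mean of the orders is at least
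$$
\int_0^{\tau_0}\left(1-\frac{\tau^k}{\tau_0^k}\right)d\tau-o(1)\ge k+3\delta.
$$
A product of $M$ basis elements whose orders add up to at least $\omega$ satisfies all the
conditions of $(*)$ attached to $\sigma_0$. By Chebyshev's inequality, the proportion of the
other products is at most $\tau_0^2/(M\delta^2)\le1/(2[E_0:\Q])$. Summing over $\sigma_0$, we
see that our system has rank at most $(\dim W)/2$.

The dimension of $W$ grows polynomially with $Q$. So Lemma \ref{lem:Siegel} gives a non zero
$R$ satisfying $(*)$, whose vector of coordinates in the basis of products of monomials has
height $O(\eps Q)$.

\medskip
\noindent{\it Step 4. Non vanishing.}
By (b), $R$ is a non zero element of the tensor product of the rings
$K[Y_{js},U_{js}]/(F_{js})$. This is a domain, since the $F_{js}$ are absolutely irreducible.
It is free over $\Q[Y]$, of rank at most $C_2/(2C_1)$. Let $P\in\Q[Y]$ be the norm of $R$.
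Then $P\ne0$. Writing $P$ as a determinant and using (b), we find for large $Q$ that
$$
h(P)=O(\eps Q),\qquad\deg_{Y_{js}}P\le D_{js}:=\lceil C_2Q/\lambda_{js}\rceil.
$$
The ratios of consecutive $D_{js}$ are at least $C_3$, and
$$
C_3(D_{11}+h(P))/D_{js}=O(\eps\lambda_{js}).
$$
If $\eps$ is small enough, then (f) rules out the conclusion of Lemma \ref{lem:Product}. Hence
some derivative of $P$ of weight at most $\eta$ is non zero at the point $y=(y_{js})$. Now
$R(Y,\Theta(Y))$ divides $P$ in $K[[Y-y]]$. It follows that there is a multi-index $a$ of weight
at most $\eta$ for which the coefficient $\xi\in K$ of $(Y-y)^a$ in $R(Y,\Theta(Y))$ is not zero.

\medskip
\noindent{\it Step 5. The product formula.}
By \eqref{eq:u}, at the index $\nu_j$ we have $d_{js}\sum_{i\in J_s}h(u_i)\le k_sQ$. Therefore
(d) gives, for large $Q$,
\begin{equation}
\label{eq:finite}
\sum_{w\nmid\infty}n_w\log|\xi|_w\le\bigl(Mk+C_1\eta+O(\eps)\bigr)Q.
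\end{equation}

An infinite place $w$ is given by an automorphism $\sigma$ of $K$. Its restrictions to the fields
$\cL_{\nu_j}$ correspond to elements $\sigma_j$ of $\Gal(\cL/\Omega)$, and these all have the same
restriction $\sigma_0$ to $E_0$. So $(*)$ applies with $\alpha_{js}=\alpha_s(\sigma_j)$. By (e), on
the product of the polydiscs we may compute $(\sigma R)(Y,\sigma\Theta(Y))$ from the corresponding
remainder of $R$. By (c) and the choices of Step 2, a term of weight $\tau$ in this remainder
contributes at most
$$
\exp\bigl(-(1-2\eps)\tau Q+O(\eps Q)\bigr).
$$
Only weights $\tau\ge\omega$ occur, and the sum of $e^{-\eps\tau Q}$ over all multi-indices is finite
and independent of $Q$. The function is thus at most $\exp(-\omega Q+O(\eps Q))$ in absolute value.
Cauchy's inequality now gives
\begin{equation}
\label{eq:infinite}
\log|\xi|_w\le\bigl(-\omega+C_1\eta+O(\eps)\bigr)Q.
\end{equation}
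From \eqref{eq:finite}, \eqref{eq:infinite} and the product formula, we get
$$
0\le Mk-\omega+2C_1\eta+O(\eps)=-(2M-1)\delta+O(\eps).
$$
This is impossible when $\eps$ is small enough.
\end{proof}

We are now ready to prove the results of Section 2.

\medskip

\noindent{\it Proof of Theorem \ref{thm:Main}.}
Assume that the points $t\in\Z^m$ with $[G:G_t]>e^{2m}\iota$ are Zariski dense. We enumerate the non
zero polynomials of $\Z[T_1,\dots,T_m]$, and for each $\nu$ we choose one of these points, say
$t^{(\nu)}$, at which the first $\nu$ polynomials do not vanish. The resulting point of $\Omega^m$ has
algebraically independent coordinates, so the constructions of this section apply to it. For almost
all $\nu$ we have $[\Omega(z_r):\Omega]=|G_{t^{(\nu)}}|$. Since
$[\Omega(z_r):\Omega]=[E_r:E_r\cap\Omega]$, it follows that
$$
n_r=[G:G_{t^{(\nu)}}]>e^{2m}\iota.
$$
But Lemmas \ref{lem:upper} and \ref{lem:lower} give $e^{-m-1}\le e^{m-1}\iota/n_r$, which is a
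contradiction.
\qed

\medskip

\noindent{\it Proof of Corollary \ref{cor:1}.}
Let $E$ be the splitting field of $F$. The polynomial $T_1^{-d_1}\cdots T_m^{-d_m}F$ has coefficients in
$\Q[1/T_1,\dots,1/T_m]$. By Hypothesis (C), its leading coefficient and its discriminant do not vanish at
the origin. So its roots are regular at every point of $Z$ above the origin, and they take distinct values
there. An element of $G$ which fixes such a point fixes every root, whence $\iota=1$. Since $G$ is
transitive on the $n$ roots, each orbit of $G_t$ has at least $n/[G:G_t]$ elements, and Theorem
\ref{thm:Main} applies. For the last assertion, recall that for $n\ge5$ a subgroup of $S_n$ of index less
than $n$ contains $A_n$.
\qed

\medskip

\noindent{\it Proof of Corollary \ref{cor:2}.}
For (i), we apply Corollary \ref{cor:1} to $T_1^{d_1}\cdots T_m^{d_m}Y^n-f$, which is obtained from $Y^n-f$
by rescaling $Y$. For (ii), we apply it to $T_m^n\Phi(T;Y,1)-c$. This polynomial is irreducible by
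Eisenstein's criterion in the variable $1/T_m$, because $\Phi(T;Y,1)$ has no repeated root. If $y\ne0$, it
has the rational root $x/y$ at the point $(t,y)$.
\qed

\section{Comments and Remarks}

We do not know the best constant in Theorem \ref{thm:Main}. The example of Section 2 places it between $2^m$
and $e^{2m}$. Our result says nothing about covers of small degree, such as double covers, for which the
Lang--Vojta conjecture still predicts degeneracy when the branch locus is general and of large degree.

The integrality of the $t_i$ was used only through the equality $h(t_i)=\log|t_i|$, namely in Lemma
\ref{lem:Runge} and in \eqref{eq:u}. Let $0<\kappa\le1$, and consider rational points with
$\log|t_i|\ge\kappa h(t_i)$ for all $i$. Then the bound of Lemma \ref{lem:Runge} is multiplied by
$\kappa^{-m_s}$, and $\mu_s$ becomes $\mu_s/\kappa$. The same proof therefore gives
$[G:G_t]\le(e/\kappa)^{2m}\iota$ for all such points outside a hypersurface.

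On the other hand, it is essential for our method that all the coordinates be large at the same place. It does
not extend as it stands to rings of $S$-integers with infinitely many units, where this may fail. Thus we have
proved the case of the Lang--Vojta conjecture described in Section 2 over $\Z$ only.

Finally, the proof of Lemma \ref{lem:lower} compares $M$ hypothetical solutions of rapidly increasing heights.
Like the proof of Roth's theorem, it is ineffective, and it gives no way of computing the exceptional
hypersurface.

\begin{thebibliography}{99}

\bibitem{Au} P. Autissier, G\'eom\'etries, points entiers et courbes enti\`eres,
{\it Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 42} (2009), 221--239.

\bibitem{Bo} E. Bombieri, On Weil's ``th\'eor\`eme de d\'ecomposition'',
{\it Amer. J. Math.} {\bf 105} (1983), 295--308.

\bibitem{BG} E. Bombieri and W. Gubler, {\it Heights in Diophantine Geometry},
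Cambridge University Press, 2006.

\bibitem{BV} E. Bombieri and J. Vaaler, On Siegel's lemma,
{\it Invent. Math.} {\bf 73} (1983), 11--32.

\bibitem{BPW} D. Bonolis, L. B. Pierce and K. Woo, Genuine and strongly genuine polynomials: with an
application to the persistence of Galois groups under specialization, arXiv:2607.01969.

\bibitem{CD} A. Castillo and R. Dietmann, On Hilbert's irreducibility theorem,
{\it Acta Arith.} {\bf 180} (2017), 1--14.

\bibitem{CGMP} R. C. Chen, N. Garcia-Fritz, S. Mathur and H. Pasten, Towards Lang--Vojta via degeneration,
arXiv:2602.06956.

\bibitem{Co} S. D. Cohen, The distribution of Galois groups and Hilbert's irreducibility theorem,
{\it Proc. London Math. Soc.} {\bf 43} (1981), 227--250.

\bibitem{CZ} P. Corvaja and U. Zannier, On integral points on surfaces,
{\it Ann. of Math.} {\bf 160} (2004), 705--726.

\bibitem{Ev} J.-H. Evertse, An explicit version of Faltings' Product Theorem and an improvement of Roth's lemma,
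{\it Acta Arith.} {\bf 73} (1995), 215--248.

\bibitem{Fa} G. Faltings, Diophantine approximation on abelian varieties,
{\it Ann. of Math.} {\bf 133} (1991), 549--576.

\bibitem{FW} G. Faltings and G. W\"ustholz, Diophantine approximations on projective spaces,
{\it Invent. Math.} {\bf 116} (1994), 109--138.

\bibitem{HL} G. Heier and A. Levin, On the degeneracy of integral points and entire curves in the complement of
nef effective divisors, {\it J. Number Theory} {\bf 217} (2020), 301--319.

\bibitem{LF} S. Le Fourn, A tubular variant of Runge's method in all dimensions, with applications to integral
points on Siegel modular varieties, {\it Algebra Number Theory} {\bf 13} (2019), 159--209.

\bibitem{Le1} A. Levin, Variations on a theme of Runge: effective determination of integral points on certain
varieties, {\it J. Th\'eor. Nombres Bordeaux} {\bf 20} (2008), 385--417.

\bibitem{Le2} A. Levin, Generalizations of Siegel's and Picard's theorems,
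{\it Ann. of Math.} {\bf 170} (2009), 609--655.

\bibitem{MR} D. McKinnon and M. Roth, Seshadri constants, Diophantine approximation, and Roth's theorem for
arbitrary varieties, {\it Invent. Math.} {\bf 200} (2015), 513--583.

\bibitem{Mu} P. M\"uller, Finiteness results for Hilbert's irreducibility theorem,
{\it Ann. Inst. Fourier} {\bf 52} (2002), 983--1015.

\bibitem{Re} G. R\'emond, Sur le th\'eor\`eme du produit,
{\it J. Th\'eor. Nombres Bordeaux} {\bf 13} (2001), 287--302.

\bibitem{RR} A. Robinson and P. Roquette, On the finiteness theorem of Siegel and Mahler concerning Diophantine
equations, {\it J. Number Theory} {\bf 7} (1975), 121--176.

\bibitem{RV} M. Ru and P. Vojta, A birational Nevanlinna constant and its consequences,
{\it Amer. J. Math.} {\bf 142} (2020), 957--991.

\bibitem{Ru} C. Runge, \"Uber ganzzahlige L\"osungen von Gleichungen zwischen zwei Ver\"anderlichen,
{\it J. Reine Angew. Math.} {\bf 100} (1887), 425--435.

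\bibitem{Si} C. L. Siegel, \"Uber einige Anwendungen diophantischer Approximationen,
{\it Abh. Preuss. Akad. Wiss. Phys.-Math. Kl.} (1929), no. 1.

\bibitem{Vo1} P. Vojta, {\it Diophantine Approximations and Value Distribution Theory},
Lecture Notes in Math. {\bf 1239}, Springer, 1987.

\bibitem{Vo2} P. Vojta, Integral points on subvarieties of semiabelian varieties, I,
{\it Invent. Math.} {\bf 126} (1996), 133--181.

\bibitem{Vo3} P. Vojta, Roth's theorem with moving targets,
{\it Amer. J. Math.} {\bf 118} (1996), 989--996.

\end{thebibliography}

\end{document}
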